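\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz-cd,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{slogan}[theorem]{Slogan}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem*{conventions}{Conventions and Notations}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\fd}{\operatorname{fd}}
\newcommand{\gd}{\operatorname{gl.dim}}
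\newcommand{\proj}{\operatorname{proj}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\silp}{\operatorname{silp}}
\newcommand{\spli}{\operatorname{spli}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}

\title{Gorenstein Asymmetry of Noetherian Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Zaks, the left and right self-injective dimensions of a two-sided noetherian ring agree when both are finite. The Gorenstein symmetry problem for noetherian rings asks whether finiteness on one side forces finiteness on the other. In this paper, we show that it does not. Over every field we construct a noetherian algebra of Krull dimension one with self-injective dimensions $1$ and $\infty$. Over every countable field we construct a counterexample which is a finitely generated noetherian domain. We also determine all possible pairs of self-injective dimensions and answer a question of Gedrich and Gruenberg.
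\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background}

\subsubsection{Gorenstein symmetry}
A two-sided noetherian ring $A$ has a right self-injective dimension $\id_AA$ and a left self-injective dimension $\id_{A^{\op}}A$. It is called \textit{Iwanaga-Gorenstein} when both are finite, and Zaks proved in 1969 that they then coincide \cite[Lemma A]{Zak69}. His result left the following question open.

\begin{question}\label{q:symmetry}
Let $A$ be a two-sided noetherian ring with $\id_AA<\infty$. Is $\id_{A^{\op}}A$ finite?
\end{question}

The answer is positive if $\id_AA=0$, because $A$ is then quasi-Frobenius. It is also positive under finiteness assumptions on finitistic dimensions; see \cite[Proposition 6.10]{AR91} and \cite{KKS92}. The special case of Artin algebras is the \textit{Gorenstein symmetry conjecture} \cite[Conjecture (13)]{ARS97}.

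\subsubsection{Injective and projective lengths}
For any ring $A$, let $\silp A$ be the supremum of the injective dimensions of projective $A$-modules, and let $\spli A$ be the supremum of the projective dimensions of injective $A$-modules. Gedrich and Gruenberg introduced these invariants in their work on complete cohomology \cite{GG87}. They agree when both are finite, and they always agree for integral group rings \cite{Emm10}. The question whether the finiteness of one implies that of the other goes back to \cite{GG87}; see also \cite{ET11}.

\subsubsection{B\"ackstr\"om orders and trivial extensions}
Our approach comes from Wei's study of a B\"ackstr\"om order $\Lambda$ with hereditary overorder $\Gamma$ \cite{Wei25}, which builds on Chen's work on radical square zero algebras \cite{Che11}. Wei identifies the syzygy functor on $\add\Gamma$ with a tensor functor $?\otimes_DM$, where $D$ is semisimple and $M$ is a bimodule. The singularity category of $\Lambda$ is then a direct limit along this functor, and the Gorenstein properties of $\Lambda$ can be read off from the trivial extension $D\oplus M$ \cite[Theorems 1.3 and 1.5]{Wei25}.

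We keep this mechanism and replace $D$ by a hereditary noetherian ring $R$. The trivial extension has finite right self-injective dimension as soon as $?\otimes_RM$ is fully faithful on projective modules. Over a semisimple ring such a functor is an equivalence, as one sees by counting simple modules, so no asymmetry arises. Over a hereditary ring there is another source of fully faithful functors, namely restriction from an overorder. To make restriction into an endofunctor, we use the following phenomenon.

\begin{slogan}\label{slogan}
A hereditary order which is non-maximal at infinitely many primes can be a proper overorder of a copy of itself.
\end{slogan}

\subsection{Main Results}

\subsubsection{Rings which are Gorenstein on one side}
Our first result answers Question \ref{q:symmetry} negatively, with the smallest possible value of $\id_AA$.

\begin{theorem}[=Corollary \ref{cor:main}]\label{intro:main}
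For every field $k$ there is a two-sided noetherian $k$-algebra $A$ of Krull dimension one such that
\[
\id_AA=1\quad\text{and}\quad\id_{A^{\op}}A=\infty .
\]
\end{theorem}

The ring is a truncated skew polynomial ring $R[x;\sigma]/(x^2)$, where $R$ is a localization of an infinite tensor product of quaternion orders. Together with the theorem of Zaks, it yields a complete list.

\begin{corollary}[=Corollary \ref{cor:pairs}]
A pair $(m,n)$ of elements of $\Z_{\geq0}\cup\{\infty\}$ is the pair of self-injective dimensions of a two-sided noetherian ring if and only if either $m=n$, or $\{m,n\}=\{d,\infty\}$ for an integer $d\geq1$.
\end{corollary}

\subsubsection{Domains and finitely generated algebras}
The ring above has nilpotent elements and is built from infinitely many generators. Both features can be removed.

\begin{theorem}[=Corollary \ref{cor:domain}]\label{intro:domain}
For every field $k$ there is a $k$-algebra $\Lambda$ which is a two-sided noetherian domain and satisfies
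\[
\id_\Lambda\Lambda<\infty\quad\text{and}\quad\id_{\Lambda^{\op}}\Lambda=\infty .
\]
If $k$ is finite or countable, then $\Lambda$ can be chosen to be finitely generated as a $k$-algebra.
\end{theorem}

\subsubsection{Applications to projective and injective modules}
Both implications in the question of Gedrich and Gruenberg fail.

\begin{corollary}[=Corollary \ref{cor:silp}]
There is a two-sided noetherian ring $A$ with
\[
\silp A=1,\quad \spli A=\infty,\qquad \silp A^{\op}=\infty,\quad \spli A^{\op}\leq2 .
\]
\end{corollary}

The same ring separates total acyclicity for projective modules from total acyclicity for injective modules (Corollary \ref{cor:acyclic}).

To our knowledge, no counterexample to Question \ref{q:symmetry} was known. Our rings are not artinian, and we do not decide the conjecture for Artin algebras. The pair $(1,\infty)$ cannot occur for an Artin algebra: if $\id_AA\leq1$, then the minimal injective cogenerator on the left is a tilting module by Bongartz's theorem \cite{Bon81}, so $\id_{A^{\op}}A\leq1$.

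Several of our tools are classical. Self-injective dimensions of trivial extensions were studied by Fossum, Griffith and Reiten \cite{FGR75} and by Minamoto and Yamaura \cite{MY20}, and Proposition \ref{prop:ext} is an elementary case of their calculations. Hereditary noetherian prime rings with infinitely many idempotent ideals were constructed by Stafford and Warfield \cite{SW84}. Infinite tensor products of division algebras go back to K\"othe, and localization at an infinite union of primes to Nagata. Jategaonkar used non-surjective endomorphisms to produce asymmetry in one-sided noetherian rings \cite{Jat69}. Resco and Small used a derivation to place an infinitely generated field inside a finitely generated noetherian algebra \cite{RS93}. Section \ref{subsec:domains} uses the idealizer technique of Robson \cite{Rob72}. The main new ingredients are Theorems \ref{thm:hereditary} and \ref{thm:affine}, which realize Slogan \ref{slogan}.

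Section \ref{sec:prelim} collects the homological facts that we need. Section \ref{sec:shifts} constructs rings which are overorders of themselves, and Section \ref{sec:main} deduces the main results. Section \ref{sec:examples} compares our rings with B\"ackstr\"om orders.

\begin{conventions}
Throughout, $k$ is a field and $\otimes$ means $\otimes_k$. \textit{Noetherian} means left and right noetherian, \textit{countable} includes finite, and a domain need not be commutative. Modules are right modules, not necessarily finitely generated, and left $A$-modules are regarded as $A^{\op}$-modules. We write $\pd$, $\fd$ and $\id$ for projective, flat and injective dimension. The category of summands of finite direct sums of copies of $X$ is $\add X$, and $\proj A:=\add A$. Krull dimension is taken in the sense of Gabriel and Rentschler.
\end{conventions}

\section{Preliminaries}\label{sec:prelim}

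\subsection{Self-injective Dimensions}

By Baer's criterion, injective dimension can be tested on finitely generated modules. Over a noetherian ring $A$, every projective module therefore has injective dimension at most $\id_AA$. We also use the following standard facts; see \cite[Chapters VI and XVI]{CE56} for (1)--(3) and \cite[1.2.9, 1.4.5, 7.5.3]{MR01} for (4).

\begin{lemma}\label{lem:standard}
Let $A$ be a noetherian ring.
\begin{enumerate}
\item For a finitely generated $A$-module $X$ and an injective left $A$-module $N$, we have $\Tor^A_i(X,N)\simeq\Hom_{A^{\op}}(\Ext^i_A(X,A),N)$. Hence $\id_AA$ is the supremum of the flat dimensions of injective left $A$-modules.
\item For a ring homomorphism $A\to T$ and a $T$-module $Y$, we have $\id_AY\leq\id_TY+\fd_{A^{\op}}T$.
\item For an $A$-module $X$, viewed as an $A[t]$-module killed by $t$, we have $\Ext^{i+1}_{A[t]}(X,A[t])\simeq\Ext^i_A(X,A)$.
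\item Let $\rho$ be an automorphism and $\delta$ a derivation of $A$. The rings $A[t^{\pm1};\rho]$ and $A[t;\delta]$ are noetherian of global dimension at most $\gd A+1$. They are domains if $A$ is a domain.
\end{enumerate}
\end{lemma}

\subsection{Syzygies over Trivial Extensions}

Let $R$ be a noetherian ring with $\gd R=d<\infty$. Let $M$ be an $(R,R)$-bimodule which is finitely generated, projective and faithful on each side. The trivial extension $A:=R\oplus M$, in which $M^2=0$, is finitely generated over $R$ on each side, so it is noetherian. We regard $R$-modules as $A$-modules killed by $M$.

Put $E:=\End_R(M)$. Left multiplication embeds $R$ in $E$, and in this way $E/R$ is a right $R$-module. The tensor powers $M^{\otimes i}$ are taken over $R$, with $M^{\otimes0}:=R$. Part (1) below is the counterpart of \cite[Proposition 4.2]{Wei25}.

\begin{proposition}\label{prop:ext}
Keep the notation above.
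\begin{enumerate}
\item For $P\in\proj R$, the module $P\otimes_RM$ lies in $\proj R$ and is a syzygy of $P$ over $A$.
\item For $i\geq0$, we have $\Ext^{i+1}_A(R,A)\simeq\Hom_R(M^{\otimes i},E/R)$.
\item If $E=R$, that is, if $?\otimes_RM$ is fully faithful on $\proj R$, then $\id_AA\leq d$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): The module $P\otimes_RM$ lies in $\add M$, and the sequence $0\to P\otimes_RM\to P\otimes_RA\to P\to0$ is exact.

(2): By (1), the $A$-module $R$ has a projective resolution with terms $M^{\otimes i}\otimes_RA$. Its differential is $n\otimes m\otimes a\mapsto n\otimes ma$ for $n\in M^{\otimes i}$ and $m\in M$. Applying $\Hom_A(?,A)$ gives a complex with terms
\[
\Hom_R(M^{\otimes i},R)\oplus\Hom_R(M^{\otimes i},M)
\]
and differential $(f,g)\mapsto(0,f\otimes_RM)$. Under the adjunction $\Hom_R(M^{\otimes i+1},M)\simeq\Hom_R(M^{\otimes i},E)$, the map $f\mapsto f\otimes_RM$ is induced by $R\subseteq E$. Since $M^{\otimes i}$ is projective, this map is injective with cokernel $\Hom_R(M^{\otimes i},E/R)$.

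(3): By (2), $\Ext^i_A(P,A)=0$ for $P\in\proj R$ and $i>0$. A finitely generated $R$-module $Y$ has a resolution of length at most $d$ by objects of $\proj R$, so $\Ext^i_A(Y,A)=0$ for $i>d$. Finally, a finitely generated $A$-module $X$ is an extension of the finitely generated $R$-modules $X/XM$ and $XM$.
\end{proof}

\section{Rings which are Overorders of Themselves}\label{sec:shifts}

\subsection{Shifts}

\begin{definition}\label{def:shift}
A \textit{shift} of a noetherian $k$-algebra $R$ is an injective, non-surjective $k$-algebra endomorphism $\sigma$ with the following two properties.
\begin{enumerate}
\item $R$ is finitely generated and projective over $\sigma(R)$ on each side.
\item $cR\subseteq\sigma(R)$ for some central non-zero-divisor $c$ of $R$.
\end{enumerate}
\end{definition}

A shift of $R$ extends coefficientwise to shifts of $R[t]$ and $R[t^{\pm1}]$.

\begin{lemma}\label{lem:shift}
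Let $\sigma$ be a shift of $R$.
\begin{enumerate}
\item Every endomorphism of the right $\sigma(R)$-module $R$ is left multiplication by an element of $R$.
\item The multiplication map $\mu:R\otimes_{\sigma(R)}R\to R$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Let $f$ be such an endomorphism and $r\in R$. Both $c$ and $rc$ lie in $\sigma(R)$, so $f(r)c=f(rc)=f(1)rc$. Hence $f(r)=f(1)r$.

(2): Surjectivity is clear. Since $a\otimes bc=abc\otimes1$, the kernel of $\mu$ is killed by $c$. But $R\otimes_{\sigma(R)}R$ is a projective right $R$-module, so $c$ acts injectively on it.
\end{proof}

\subsection{Two Quaternion Orders}

Let $B$ be the skew Laurent extension of $k[s]$ given by
\[
B:=k[s][j^{\pm1}],\qquad js=(1-s)j.
\]
The elements $z:=s(1-s)$ and $u:=j^2$ are central, and $B$ is free over $k[z,u^{\pm1}]$ with basis $1,s,sj,j$. The element $w:=sj$ satisfies
\begin{equation}\label{eq:w}
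ws=(1-s)w,\qquad w^2=zu,\qquad sw=w-zj .
\end{equation}
Hence
\[
H:=k[s,u^{\pm1}]\oplus k[s,u^{\pm1}]\,w
\]
is a subalgebra of $B$. It is free over $k[z,u^{\pm1}]$ with basis $1,s,sj,zj$.

\begin{lemma}\label{lem:blocks}
We have $wH=Hw$, and there are isomorphisms of $k[u^{\pm1}]$-algebras
\[
B/zB\simeq M_2(k)\otimes k[u^{\pm1}],\qquad H/wH\simeq(k\times k)\otimes k[u^{\pm1}].
\]
\end{lemma}

\begin{proof}
The first isomorphism is given by
\[
s\mapsto\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad j\mapsto\begin{pmatrix}0&u\\1&0\end{pmatrix};
\]
this respects the relations and sends the basis $1,s,sj,j$ to a basis. By \eqref{eq:w}, $wH=Hw=zk[s,u^{\pm1}]\oplus k[s,u^{\pm1}]w$. Thus $H/wH=k[s,u^{\pm1}]/(s(1-s))$.
\end{proof}

\subsection{A Hereditary Domain with a Shift}\label{subsec:hereditary}

Fix a countable set $\cN$, a permutation $\sigma$ of $\cN$ and a subset $\Sigma\subseteq\cN$ such that
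\[
\sigma(\Sigma)=\Sigma\sqcup\{\nu_0\}
\]
for some $\nu_0\in\cN$. The \textit{basic choice} is $\cN=\Z$, $\sigma(n)=n+1$, $\Sigma=\Z_{\leq0}$ and $\nu_0=1$. A second choice will be used in Section \ref{subsec:affine}.

For $\nu\in\cN$, take a copy $H_\nu\subseteq B_\nu$ of $H\subseteq B$, with elements $s_\nu,j_\nu,z_\nu,u_\nu,w_\nu$. The algebra $\bigotimes_\nu B_\nu$ is the union of the finite tensor products. Each of these is an iterated skew Laurent extension of a polynomial ring, so $\bigotimes_\nu B_\nu$ is a domain. It is free over the central subalgebra
\[
O:=k[z_\nu,u_\nu^{\pm1}\mid\nu\in\cN].
\]
Let $C$ be the localization of $O$ at the multiplicative set of elements which are divisible by none of the $z_\nu$. Put $O^{(\nu)}:=k[u_\nu^{\pm1}][z_\lambda,u_\lambda^{\pm1}\mid\lambda\neq\nu]$, so that $O=O^{(\nu)}[z_\nu]$.

\begin{lemma}\label{lem:C}
Every non-zero element of $C$ is a unit times a monomial in the $z_\nu$. Moreover, $C/z_\nu C$ is the fraction field $F_\nu$ of $O^{(\nu)}$.
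\end{lemma}

\begin{proof}
The first statement holds by construction. No element inverted in $C$ vanishes modulo $z_\nu$, so $C/z_\nu C$ is a localization of $O^{(\nu)}$ inside $F_\nu$. If $0\neq f\in O^{(\nu)}$, then $f+z_\nu$ is divisible by no $z_\lambda$. Hence $f$ is invertible in $C/z_\nu C$.
\end{proof}

Define
\[
(R_\nu,\varpi_\nu):=\begin{cases}(H_\nu,w_\nu)&\text{if }\nu\in\Sigma,\\ (B_\nu,z_\nu)&\text{if }\nu\notin\Sigma,\end{cases}
\qquad R:=C\otimes_O\bigotimes_{\nu}R_\nu\ \subseteq\ \Delta:=C\otimes_O\bigotimes_\nu B_\nu .
\]
Both $R$ and $\Delta$ are domains, and they are countable if $k$ is countable. Permuting the indices defines an automorphism $\sigma$ of $\Delta$ which maps $C$ onto $C$.

\begin{theorem}\label{thm:hereditary}
The algebra $R$ is a hereditary noetherian domain of Krull dimension one, and $\sigma$ restricts to a shift of $R$, with $c=z_{\nu_0}$.
\end{theorem}

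\begin{proof}
We use twice the fact that a domain which is a union of finite dimensional algebras over a field is a division ring.

Firstly, we show that $R/\varpi_\nu R$ is a semisimple ring. Different tensor factors commute, so $\varpi_\nu R=R\varpi_\nu$. Consider
\[
D_\nu:=F_\nu\otimes_{O^{(\nu)}}\Bigl(k[u_\nu^{\pm1}]\otimes\bigotimes_{\lambda\neq\nu}R_\lambda\Bigr).
\]
It is a central localization of a subring of $\bigotimes_\lambda B_\lambda$, hence a domain. Any $r$ of the factors $R_\lambda$ generate an $F_\nu$-subalgebra of dimension $4^r$. Thus $D_\nu$ is a division ring. Lemmas \ref{lem:blocks} and \ref{lem:C} give
\begin{equation}\label{eq:fibres}
R/\varpi_\nu R\simeq\begin{cases}D_\nu\times D_\nu&\text{if }\nu\in\Sigma,\\ M_2(D_\nu)&\text{if }\nu\notin\Sigma.\end{cases}
\end{equation}
Since $\varpi_\nu R\simeq R$, the simple summands of $R/\varpi_\nu R$ have projective dimension at most one over $R$.

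Secondly, let $N$ be a non-zero right ideal of $R$ and take $0\neq a\in N$. The localization of $R$ at $C\setminus\{0\}$ is a division ring, by the same argument as for $D_\nu$. So $a^{-1}=bf^{-1}$ with $b\in R$ and $0\neq f\in C$, and $f=ab\in N$. By Lemma \ref{lem:C} and the relation $w_\nu^2=z_\nu u_\nu$, we have $fR=\varpi_{\nu_1}\cdots\varpi_{\nu_r}R$ for some indices $\nu_i$, not necessarily distinct. The right ideals $\varpi_{\nu_1}\cdots\varpi_{\nu_i}R$ give a filtration of $R/fR$ whose factors are isomorphic to the modules $R/\varpi_{\nu_i}R$. Hence $R/fR$ has finite length, and its composition factors have projective dimension at most one.

It follows that $N/fR$, and hence $N$, is finitely generated. It also follows that $\pd_R(R/N)\leq1$, so $N$ is projective. The same argument applies to left ideals. Thus $R$ is hereditary and noetherian. It has Krull dimension one, because its proper cyclic modules have finite length and it is not a division ring.

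Thirdly, $\sigma(R)$ is the ring obtained by replacing $\Sigma$ with $\sigma(\Sigma)$. Writing $R^\circ:=\bigotimes_{\nu\neq\nu_0}R_\nu$, we have
\[
\sigma(R)=C\otimes_O(H_{\nu_0}\otimes R^\circ)\ \subseteq\ C\otimes_O(B_{\nu_0}\otimes R^\circ)=R .
\]
Both rings are free over $C$, and $c=z_{\nu_0}$ is not a unit of $C$. Comparing the bases $1,s,sj,zj$ and $1,s,sj,j$ shows that $cR\subseteq\sigma(R)$ and $j_{\nu_0}\notin\sigma(R)$. As a $\sigma(R)$-bimodule, $R$ is isomorphic to the ideal $cR$ of the hereditary noetherian ring $\sigma(R)\simeq R$. Therefore it is finitely generated and projective on each side.
\end{proof}

\subsection{A Finitely Generated Domain with a Shift}\label{subsec:affine}

We next adjoin a derivation which produces all of $R$ from finitely many elements. It will commute with $\sigma$ up to an inner derivation, which is enough for the shift to extend.

\begin{theorem}\label{thm:affine}
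Assume that $k$ is countable. Then there is a finitely generated $k$-algebra $\widetilde R$ which is a noetherian domain of global dimension at most two and has a shift.
\end{theorem}

To prove this, we apply Section \ref{subsec:hereditary} to
\[
\cN=\Z_{\geq0}\times\Z,\qquad\sigma(m,n)=(m,n+1),\qquad\Sigma=\{(0,n)\mid n\leq0\}.
\]
We call a pair $p=(m,n)$ with $m\geq1$ a \textit{site}. Let $G_p$ be the list of the twelve elements
\[
s_\nu,\quad j_\nu,\quad j_\nu^{-1},\quad(1-4z_\nu)^{-1}\qquad\text{for }\nu=(3m-2,n),\ (3m-1,n),\ (3m,n),
\]
and let $L_p\subseteq R$ be the $k$-algebra which they generate. The algebras $L_p$ of distinct sites commute with each other and with all $R_{(0,n)}$.

The polynomial $X^2-X+z$ has discriminant $1-4z$. So, in every characteristic, $B[(1-4z)^{-1}]$ is the cyclic algebra defined by a quadratic Galois extension and the unit $u$. In particular it is an Azumaya algebra. Consequently $L_p$ is an Azumaya algebra, free of rank $64$ over its centre $Z_p$. This means that every $Z_p$-linear endomorphism of $L_p$ has the form $a\mapsto\sum_l\alpha_la\beta_l$ with $\alpha_l,\beta_l\in L_p$. Choose $Z_p$-bases $1,b_{p,1},\dots,b_{p,63}$ of $L_p$ such that $\sigma(b_{p,i})=b_{\sigma(p),i}$.

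\begin{lemma}\label{lem:extract}
Let $h=\sum_{i=1}^{63}b_{p,i}g_i$, where each $g_i\in R$ commutes with $L_p$. Any subring of $R$ containing $L_p$ and $[h,L_p]$ contains all the $g_i$.
\end{lemma}

\begin{proof}
Write the coordinate function $L_p\to Z_p$ of $b_{p,i}$ as $a\mapsto\sum_l\alpha_la\beta_l$. It vanishes at $1$, so $\sum_l\alpha_l\beta_l=0$. Hence $\sum_l\alpha_l[h,\beta_l]=\sum_l\alpha_lh\beta_l=g_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Enumerate $C=\{c_1,c_2,\dots\}$. For a site $p=(m,n)$, define $g_{p,1},\dots,g_{p,63}\in R$ by the following table, all unspecified entries being zero.
\[
\begin{array}{c|l|l}
i&g_{p,i}&\text{condition}\\\hline
1,\dots,12&G_{(m+1,n)}&\text{none}\\
13,\dots,24&G_{(1,n+1)}&m=1,\ n\geq0\\
25,\dots,36&G_{(1,n-1)}&m=1,\ n\leq0\\
37&s_{(0,n)}&m=1\\
38&w_{(0,n)}\text{ if }n\leq0,\quad j_{(0,n)}\text{ if }n>0&m=1\\
39&\sigma^n(c_m)&\text{none}
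\end{array}
\]
All these elements commute with $L_p$. Call $q$ a \textit{child} of $p$ if $G_q$ occurs in one of the first three rows for $p$. This makes the set of sites into a tree with root $(1,0)$. Put
\[
h_p:=\sum_ib_{p,i}g_{p,i}\in R,\qquad\delta:=\sum_p[h_p,?].
\]
Each tensor factor $R_\nu$ commutes with all but at most two of the $h_p$, and $C$ is central. So $\delta$ is a well-defined $C$-linear derivation of $R$. Let
\[
\widetilde R:=R[\theta;\delta],\qquad[\theta,r]=\delta(r)\quad(r\in R).
\]
By Theorem \ref{thm:hereditary} and Lemma \ref{lem:standard}(4), this is a noetherian domain of global dimension at most two.

Firstly, we show that the $k$-subalgebra $U$ generated by $\theta$ and $G_{(1,0)}$ is $\widetilde R$. We prove by induction along the tree that $U$ contains $L_p$ and all $g_{p,i}$, and hence $h_p$. If $p$ is the root, then $L_p\subseteq U$ and $[h_p,a]=\delta(a)\in U$ for $a\in L_p$. If $p$ is a child of $p'$, then $L_p\subseteq U$ and $h_{p'}\in U$ by induction, and
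\[
[h_p,a]=\delta(a)-[h_{p'},a]\in U\qquad(a\in L_p).
\]
In both cases Lemma \ref{lem:extract}, applied to $U\cap R$, gives $g_{p,i}\in U$. In particular $U$ contains every $c_m$, so $C\subseteq U$. The algebras $L_p$ and the elements in rows 37 and 38 generate $R$ over $C$. Hence $U=\widetilde R$.

Secondly, we extend $\sigma$. The table shows that $\sigma(h_p)=h_{\sigma(p)}$ unless $p=(1,-1)$ or $p=(1,0)$. Therefore
\[
h:=\sum_p\bigl(\sigma(h_p)-h_{\sigma(p)}\bigr)
\]
is a finite sum and lies in $R$. Put $\theta':=\theta+h$. For $r\in R$ we have
\[
\sigma(\delta(r))=\sum_p[\sigma(h_p),\sigma(r)]=\delta(\sigma(r))+[h,\sigma(r)]=[\theta',\sigma(r)].
\]
So $\sigma$ extends to an endomorphism of $\widetilde R$ with $\sigma(\theta)=\theta'$. The powers of $\theta'$ form a left and a right $R$-basis of $\widetilde R$. Hence the extension is injective, and
\[
\sigma(\widetilde R)=\bigoplus_{i\geq0}\sigma(R)\theta'^{\,i}=\bigoplus_{i\geq0}\theta'^{\,i}\sigma(R)\neq\widetilde R .
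\]
It follows that multiplication gives isomorphisms
\[
R\otimes_{\sigma(R)}\sigma(\widetilde R)\simeq\widetilde R\simeq\sigma(\widetilde R)\otimes_{\sigma(R)}R .
\]
Thus $\widetilde R$ is finitely generated and projective over $\sigma(\widetilde R)$ on each side. Finally, $c=z_{\nu_0}$ is central in $\widetilde R$ because $\delta(c)=0$, and $c\widetilde R\subseteq\sigma(\widetilde R)$.
\end{proof}

\section{Self-injective Dimensions of Rings Associated to Shifts}\label{sec:main}

\subsection{Trivial Extensions}

For a shift $\sigma$ of $R$, define
\[
A(R,\sigma):=R\oplus Rx,\qquad xr=\sigma(r)x,\qquad x^2=0.
\]
This is the trivial extension of $R$ by the bimodule $M:=Rx$.

\begin{theorem}\label{thm:main}
Let $R$ be a noetherian $k$-algebra with $\gd R=d<\infty$, and let $\sigma$ be a shift of $R$. Then $A:=A(R,\sigma)$ is noetherian, and
\[
\id_AA\leq d,\qquad\id_{A^{\op}}A=\infty .
\]
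\end{theorem}

\begin{proof}
The left $R$-module $M$ is free of rank one. Under the isomorphism $R\simeq\sigma(R)$, the right $R$-module $M$ corresponds to the right $\sigma(R)$-module $R$. So $M$ is finitely generated, projective and faithful on each side, and $A$ is noetherian. By Lemma \ref{lem:shift}(1) we have $\End_R(M)=R$. Proposition \ref{prop:ext}(3) gives $\id_AA\leq d$.

On the other hand, $(a+bx)x=ax$ for $a,b\in R$. So right multiplication by $x$ has kernel and image $Rx$, and
\begin{equation}\label{eq:periodic}
\cdots\xrightarrow{\ \cdot x\ }A\xrightarrow{\ \cdot x\ }A\xrightarrow{\ \cdot x\ }A\xrightarrow{\ \cdot x\ }\cdots
\end{equation}
is an acyclic complex of free left modules. Its left half resolves $R=A/Ax$. Applying $\Hom_{A^{\op}}(?,A)$ turns the differential into left multiplication by $x$. Since $x(a+bx)=\sigma(a)x$, this map has kernel $Rx$ and image $\sigma(R)x$. Therefore
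\[
\Ext^i_{A^{\op}}(R,A)\simeq R/\sigma(R)\neq0\qquad\text{for all }i\geq1.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:main}
Let $(R,\sigma)$ be as in Theorem \ref{thm:hereditary}. Then $A:=A(R,\sigma)$ is a noetherian $k$-algebra of Krull dimension one with $\id_AA=1$ and $\id_{A^{\op}}A=\infty$.
\end{corollary}

\begin{proof}
The ideal $Rx$ is nilpotent, so $A$ has the same Krull dimension as $R$. By Theorem \ref{thm:main}, it remains to exclude $\id_AA=0$. In that case $A$ would be quasi-Frobenius and hence artinian, which it is not.
\end{proof}

\begin{corollary}\label{cor:pairs}
A pair $(m,n)$ of elements of $\Z_{\geq0}\cup\{\infty\}$ equals $(\id_AA,\id_{A^{\op}}A)$ for some noetherian ring $A$ if and only if either $m=n$, or $\{m,n\}=\{d,\infty\}$ for an integer $d\geq1$.
\end{corollary}

\begin{proof}
Necessity follows from \cite[Lemma A]{Zak69} and the left-right symmetry of quasi-Frobenius rings. The pairs with $m=n$ are realized by polynomial rings over $k$ and by $k[a,b]/(a,b)^2$.

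Let $A=A(R,\sigma)$ be as in Corollary \ref{cor:main}. The ring $A[t_1,\dots,t_{d-1}]$ equals $A(R[t_1,\dots,t_{d-1}],\sigma)$. By Theorem \ref{thm:main}, its right self-injective dimension is at most $d$ and its left one is infinite. By Lemma \ref{lem:standard}(3), the right one is at least $d$. This realizes $(d,\infty)$, and the opposite ring realizes $(\infty,d)$.
\end{proof}

\subsection{Noetherian Domains}\label{subsec:domains}

In \cite[Corollary 1.4]{Wei25}, an order is replaced by a trivial extension. We now go in the opposite direction. The next lemma transfers self-injective dimensions from a given ring to a subring of a ring of finite global dimension.

\begin{lemma}\label{lem:conductor}
Let $\Gamma$ be a noetherian $k$-algebra with $\gd\Gamma=g<\infty$. Let $J\subseteq I\subseteq\Lambda\subseteq\Gamma$, where $J$ is an ideal of $\Gamma$, $I$ is a right ideal of $\Gamma$, and $\Lambda$ is a subalgebra in which $I$ is an ideal. Put $A:=\Lambda/I$, and assume the following.
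\begin{itemize}
\item[(a)] $\Gamma I=\Gamma$.
\item[(b)] $\Gamma/J$ is a noetherian $\Lambda$-module on each side.
\item[(c)] $\Gamma/I$ is a projective left $A$-module.
\end{itemize}
Then the following statements hold.
\begin{enumerate}
\item $\Lambda$ is noetherian.
\item $\id_\Lambda\Lambda\leq1+\max\{g,\id_AA\}$.
\item $\id_{\Lambda^{\op}}\Lambda\geq\id_{A^{\op}}A$.
\item If $\Gamma$ and $A$ are finitely generated $k$-algebras, then so is $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): By (b) and $J\subseteq\Lambda$, the ring $\Gamma$ is finitely generated over $\Lambda$ on each side. For a right ideal $N$ of $\Lambda$ we have $NJ\subseteq N\subseteq N\Gamma$. The right ideal $NJ$ of $\Gamma$ is finitely generated over $\Gamma$, hence over $\Lambda$. The module $N\Gamma/NJ$ is finitely generated over $\Gamma/J$, hence noetherian over $\Lambda$. So $N$ is finitely generated. Left ideals are treated symmetrically.

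For the remaining parts, use (a) to choose generators $x_1,\dots,x_r$ of the right ideal $I$ of $\Gamma$ and elements $\gamma_l\in\Gamma$ with $\sum_l\gamma_lx_l=1$. Then
\begin{equation}\label{eq:dualbasis}
y=\sum_l(y\gamma_l)x_l\quad\text{and}\quad y\gamma_l\in I\qquad\text{for all }y\in I.
\end{equation}
Thus $I=I^2$, and $I$ is a finitely generated projective left $\Lambda$-module by the dual basis lemma. In particular $\pd_{\Lambda^{\op}}A\leq1$. By (c), the left $\Lambda$-module $\Gamma/I$ has projective dimension at most one, and hence so does $\Gamma$.

(2): Lemma \ref{lem:standard}(2), applied to $\Lambda\to\Gamma$ and $\Lambda\to A$, gives $\id_\Lambda I\leq g+1$ and $\id_\Lambda A\leq\id_AA+1$. Now use the exact sequence $0\to I\to\Lambda\to A\to0$.

(3): This sequence is a projective resolution of $A$ on the left, so $\id_{\Lambda^{\op}}A\leq\id_{\Lambda^{\op}}\Lambda$. Since $A\otimes_\Lambda I=I/I^2=0$, it also gives $A\otimes^{\mathbf L}_\Lambda A\simeq A$. Hence $A\otimes^{\mathbf L}_\Lambda X\simeq X$ for every left $A$-module $X$. By adjunction, $\Ext^i_{A^{\op}}(X,A)\simeq\Ext^i_{\Lambda^{\op}}(X,A)$. Therefore $\id_{A^{\op}}A\leq\id_{\Lambda^{\op}}A$.

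(4): We adapt an argument of Montgomery and Small \cite{MS81}. Let $G$ be a finite generating set of $\Gamma$. By \eqref{eq:dualbasis}, $I$ is spanned over $k$ by the elements $x_a\omega x_b$, where $\omega$ is a word in $G$. For $\gamma\in G$ we have
\[
x_a\gamma\omega x_b=\sum_l(x_a\gamma\gamma_l)(x_l\omega x_b).
\]
By induction on the length of words, $I$ lies in the subalgebra generated by the finitely many elements $x_ax_b$ and $x_a\gamma\gamma_l$ of $I$. Together with lifts of generators of $A$, they generate $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:gluing}
Let $T$ be a noetherian $k$-algebra of finite global dimension with a shift $\sigma$. Let $\pi:\Gamma\to M_3(T)$ be a surjection of $k$-algebras, where $\Gamma$ is noetherian of finite global dimension. Define
\[
\Lambda:=\pi^{-1}\left\{\begin{pmatrix}t_1&t_2&t_3\\0&a&b\\0&0&\sigma(a)\end{pmatrix}\ \middle|\ t_1,t_2,t_3,a,b\in T\right\}.
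\]
Then $\Lambda$ is noetherian, and
\[
\id_\Lambda\Lambda\leq1+\max\{\gd\Gamma,\gd T\},\qquad\id_{\Lambda^{\op}}\Lambda=\infty .
\]
If $\Gamma$ and $T$ are finitely generated $k$-algebras, then so is $\Lambda$.
\end{proposition}

\begin{proof}
Put $J:=\ker\pi$ and $I:=\pi^{-1}(e_{11}M_3(T))$. Then $I$ is a right ideal of $\Gamma$ and an ideal of $\Lambda$. Sending the displayed matrix to $a+bx$ identifies $\Lambda/I$ with $A:=A(T,\sigma)$. By Theorem \ref{thm:main}, it suffices to verify the assumptions of Lemma \ref{lem:conductor}.

Condition (a) holds because $\Gamma I$ contains $J$ and maps onto $M_3(T)e_{11}M_3(T)=M_3(T)$.

For (b), the ring $\Lambda/J$ contains the noetherian subring of diagonal matrices $\operatorname{diag}(t_1,a,\sigma(a))$, which is isomorphic to $T\times T$. By Definition \ref{def:shift}(1), $M_3(T)$ is finitely generated over this subring on each side.

For (c), the left $A$-module $\Gamma/I$ is the direct sum of three copies of the module $T^2$ of columns. Let ${}_\sigma T$ denote $T$ with the left action through $\sigma$; it is a projective left $T$-module. Consider the $A$-linear map
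\[
A\otimes_T{}_\sigma T\longrightarrow T^2,\qquad(a+bx)\otimes t\longmapsto\begin{pmatrix}bt\\ \sigma(a)t\end{pmatrix}.
\]
Its source is $(T\otimes_{\sigma(T)}T)\oplus T$, and the map is the direct sum of the multiplication map and the identity. By Lemma \ref{lem:shift}(2) it is bijective. Hence $T^2$ is projective.
\end{proof}

\begin{corollary}\label{cor:domain}
For every field $k$ there is a $k$-algebra $\Lambda$ which is a noetherian domain with $\id_\Lambda\Lambda\leq7$ and $\id_{\Lambda^{\op}}\Lambda=\infty$. If $k$ is countable, then $\Lambda$ can be chosen to be finitely generated.
\end{corollary}

\begin{proof}
Let $(R,\sigma)$ be given by Theorem \ref{thm:affine} if $k$ is countable, and by Theorem \ref{thm:hereditary} otherwise. Put
\[
T:=R[t^{\pm1}],\qquad\Gamma:=R[v_1,v_2,v_3][\eta^{\pm1};\rho],
\]
where $\rho$ fixes $R$ and sends $v_1\mapsto v_2\mapsto v_3\mapsto v_1$. By Lemma \ref{lem:standard}(4), both rings are noetherian domains of global dimension at most six. They are finitely generated if $R$ is. The assignment
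\[
r\mapsto r\cdot1\quad(r\in R),\qquad v_i\mapsto e_{ii},\qquad\eta\mapsto e_{21}+e_{32}+te_{13}
\]
respects the relations and defines a homomorphism $\pi:\Gamma\to M_3(T)$. Since $\pi(\eta^3)=t$, its image contains $T$, $e_{21}$, $e_{32}$ and $e_{13}$. So $\pi$ is surjective, and Proposition \ref{prop:gluing} gives the required subring $\Lambda$ of the domain $\Gamma$.
\end{proof}

\subsection{Projective and Injective Modules}

In this subsection, $k$ is countable and $A$ is the ring of Corollary \ref{cor:main}. Then $A$ is countable.

\begin{corollary}\label{cor:silp}
We have $\silp A=1$, $\spli A=\infty$, $\silp A^{\op}=\infty$ and $\spli A^{\op}\leq2$.
\end{corollary}

\begin{proof}
Since $A$ is noetherian, $\silp A=\id_AA$ and $\silp A^{\op}=\id_{A^{\op}}A$. By Lemma \ref{lem:standard}(1) for $A^{\op}$, the flat dimensions of injective right modules are unbounded, so $\spli A=\infty$. By the same statement for $A$, injective left modules have flat dimension at most one. Over a countable ring every flat module has projective dimension at most one \cite{Sim74}. Hence $\spli A^{\op}\leq2$.
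\end{proof}

An acyclic complex $P$ of projective modules is \textit{totally acyclic} if $\Hom(P,Q)$ is acyclic for all projective modules $Q$. The notion for complexes of injective modules is dual. Consider the following two properties of a ring.
\begin{itemize}
\item[(P)] Every acyclic complex of projective modules is totally acyclic.
\item[(I)] Every acyclic complex of injective modules is totally acyclic.
\end{itemize}
Iyengar and Krause proved that they are equivalent for commutative noetherian rings with a dualizing complex \cite{IK06}. For noetherian rings in general, neither implies the other.

\begin{corollary}\label{cor:acyclic}
The ring $A$ satisfies {\rm(P)} but not {\rm(I)}. The ring $A^{\op}$ satisfies {\rm(I)} but not {\rm(P)}.
\end{corollary}

\begin{proof}
The two positive statements follow by dimension shifting from $\silp A<\infty$ and $\spli A^{\op}<\infty$. Let $P$ be the complex \eqref{eq:periodic}. We saw that $\Hom_{A^{\op}}(P,A)$ is not acyclic, so $A^{\op}$ fails (P).

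Write $(?)^*=\Hom_k(?,k)$. Then $P^*$ is an acyclic complex of injective right modules, and $A^*$ is injective. The complex
\[
\Hom_A(A^*,P^*)\simeq(A^*\otimes_AP)^*\simeq\Hom_{A^{\op}}(P,A)^{**}
\]
is not acyclic. So $A$ fails (I).
\end{proof}

\section{Examples}\label{sec:examples}

In this section, $(R,\sigma)$ is the ring of Theorem \ref{thm:hereditary} for the basic choice $\cN=\Z$, $\Sigma=\Z_{\leq0}$, and $M=Rx$. We compute the analogues of the invariants used in \cite{Wei25}.

\begin{example}
The singularity category of a B\"ackstr\"om order is described by the algebra $\varinjlim\End_D(M^{\otimes i})$. For our bimodule this limit depends on the side. On the right, $?\otimes_RM$ is fully faithful on $\proj R$, so all transition maps are bijective and
\[
\varinjlim\End_R(M^{\otimes i})=R .
\]
On the left, identify $M^{\otimes i}$ with $Rx^i\subseteq\Delta[x^{\pm1};\sigma]$. Its endomorphisms are the right multiplications by elements of $\sigma^{-i}(R)$. This is the order whose factors are $H_n$ exactly for $n\leq-i$. Hence
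\[
\varinjlim\End_{R^{\op}}(M^{\otimes i})^{\op}=\bigcup_{i\geq0}\sigma^{-i}(R)=\Delta ,
\]
and no transition map is surjective.
\end{example}

\begin{example}
By \eqref{eq:fibres}, $R$ has one simple module $S_n$ for each $n>0$, and two simple modules $S_n^+$ and $S_n^-$ for each $n\leq0$, on which $s_n$ acts as $1$ and $0$ respectively. The functor $?\otimes_RM$ is restriction along $\sigma$.

For $n\neq1$, the element $z_1$ is invertible modulo $z_n$, so $\sigma(R)$ maps onto $R/\varpi_nR$ and simple modules stay simple. The image of $\sigma(R)$ in $R/z_1R=M_2(D_1)$ consists of the upper triangular matrices. Drawing an arrow from $S$ to each composition factor of $S\otimes_RM$, we obtain
\[
\begin{tikzcd}[row sep=0.2em,column sep=1.8em]
&&&S_0^+\arrow[r]&S_{-1}^+\arrow[r]&\cdots\\
\cdots\arrow[r]&S_2\arrow[r]&S_1\arrow[ur]\arrow[dr]&&&\\
&&&S_0^-\arrow[r]&S_{-1}^-\arrow[r]&\cdots
\end{tikzcd}
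\]
For a Gorenstein B\"ackstr\"om order the corresponding quiver is a union of cycles \cite[Theorem 1.5]{Wei25}. Here the fork shows that $M$ is not invertible. It is nevertheless compatible with full faithfulness, because $S_1\otimes_RM$ is a non-split extension of its two composition factors.
\end{example}

\begin{example}
Apply Proposition \ref{prop:gluing} to the evaluation map $M_3(R[t])\to M_3(R)$ at $t=0$. We obtain
\[
\Lambda=\left\{(\gamma_{ij})\in\begin{pmatrix}R[t]&R[t]&R[t]\\ tR[t]&R[t]&R[t]\\ tR[t]&tR[t]&R[t]\end{pmatrix}\ \middle|\ \gamma_{33}(0)=\sigma(\gamma_{22}(0))\right\}.
\]
This ring is prime, since it contains a non-zero ideal of $M_3(R[t])$. It is noetherian with $\id_\Lambda\Lambda\leq3$ and $\id_{\Lambda^{\op}}\Lambda=\infty$. If one replaces $R[t]$ by $k[\![t]\!]$ and $\sigma$ by the identity, the same formula gives, up to a cyclic renumbering, the smallest Iwanaga-Gorenstein B\"ackstr\"om order in \cite[Example 5.3(2)]{Wei25}. Twisting the single gluing condition by a shift thus preserves finiteness on exactly one side.
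\end{example}

\begin{remark}
Any ring $R$ with a shift has infinitely many idempotent ideals. Indeed, $M$ is not a generator on the right, for otherwise it would be an invertible bimodule and $\sigma$ would be surjective. Since $?\otimes_RM$ is fully faithful, the chain $\add R\supseteq\add M\supseteq\add M^{\otimes2}\supseteq\cdots$ is strictly descending. Hence so is the chain of trace ideals, and these are idempotent. In particular $R$ is not semiperfect, so a shift in the sense of Definition \ref{def:shift} cannot produce an Artin algebra or an order over a complete local ring.
\end{remark}

\end{document}
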